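# Multiplicity one for strongly tempered symplectic representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a $p$-adic field, $V$ a symplectic representation of $G$ with Weil representation $\omega$, and $H\subseteq G$ a connected reductive subgroup. We call these data strongly tempered if their weights satisfy a certain linear inequality. Under this assumption we prove that $\pi\otimes\omega$ has no higher $H$-homology when $\pi$ is tempered or, more generally, a standard module. We also prove that the multiplicities of all irreducible representations are bounded by those of the tempered ones. As a consequence we obtain a multiplicity one theorem for multiplicity free symplectic representations and the Hamiltonian varieties induced from them. The proofs use no classification and no analysis of nilpotent orbits.

## 1. Introduction

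Let $V$ be a symplectic representation of a connected reductive group $G$. It is called *multiplicity free* if the $G$-invariants in the Weyl algebra of $V$ commute with each other. Such representations were classified by Knop [Kn1] and Losev [Lo].

Now let the ground field $F$ be a finite extension of $\mathbb Q_p$. Then the Weyl algebra is replaced by the Weil representation $\omega$ of a double cover $\tilde G$ of $G(F)$. The terminology suggests the question whether
$$\dim\operatorname{Hom}_{\tilde G}(\omega,\pi)\le1\quad\text{for every irreducible }\pi .\tag{1.1}$$
We put this question in a wider setting. Let $H\subseteq G$ be a connected reductive subgroup and $\pi$ a genuine smooth representation of $\tilde G$. Then $H(F)$ acts on $\pi\otimes\omega$.

**Definition:** The *multiplicity* $m(\pi)\in\mathbb N\cup\{\infty\}$ is the dimension of the space of coinvariants $(\pi\otimes\omega)_{H(F)}$.

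The geometric object behind $m(\pi)$ is the Hamiltonian $G$-variety
$$X=G\times^H(\mathfrak h^\perp\oplus V).\tag{1.2}$$
For $H=G$ we have $X=V$, and $m(\pi^\vee)$ is the left hand side of (1.1). For $V=0$ we have $X=T^*(G/H)$. Varieties of this kind are basic examples in relative Langlands duality [BZSV].

Multiplicity one is known for two large families. The first consists of Howe's dual pairs [LST], [GT]. The second consists of the Gan–Gross–Prasad models, treated by Aizenbud–Gourevitch–Rallis–Schiffmann [AGRS] and Sun [Su]. Recently, Ge [Ge1], [Ge2] settled several further models. All these proofs depend on the particular model.

The models of the second family are *strongly tempered*: matrix coefficients of tempered representations are integrable over $H(F)$. For these models Prasad [Pr1] conjectured that the higher homology of tempered representations vanishes. The same is expected of all strongly tempered spherical varieties; see [WZ] for this class. For general linear groups the vanishing was proved by Chan–Savin [CS] and extended to standard modules by Chan [Ch]. The tempered case for other classical groups is due to R. Chen [Che]. Mœglin–Waldspurger [MW] reduced multiplicities of standard modules to tempered ones for special orthogonal groups. Sakellaridis–Venkatesh [SV, §6.4] showed that integration of matrix coefficients detects distinguished tempered representations for strongly tempered wavefront varieties.

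In the present paper we prove, for every strongly tempered triple $(G,H,V)$:

- Tempered representations have no higher homology, and integration of matrix coefficients is non-degenerate on their coinvariants (Theorem 2.1).
- Standard modules have no higher homology, and their multiplicities are bounded by the tempered ones (Theorem 2.2).

Neither statement requires $X$ to be multiplicity free. When it is, in a strict sense which can be read off from Knop's tables, we deduce $m(\pi)\le1$ for all irreducible $\pi$ (Theorem 2.4). For example, (1.1) holds for $Sp_4\times G_2$ acting on $F^4\otimes F^7$.

We compute homology with the coefficient systems of Schneider–Stuhler [SS], placed on the building of $H$. The alternating sums of idempotents and the convexity properties which we use go back to Meyer–Solleveld [MS]. Bounded contractions of such complexes were used by Opdam–Solleveld [OS]. We construct an *equivariant* contraction whose entries are matrix coefficients, so that it can be summed over $H$. For standard modules the sum diverges. There we use that a dominant exponent defines convex functions on the building, and this allows us to contract a complex of Hardy spaces instead. The last step is the argument of Gelfand–Kazhdan [GK], which is then needed only for generic double cosets.

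We do not treat archimedean fields, Whittaker inductions, or triples which are not strongly tempered. The last class includes the dual pairs and many other entries of Knop's tables.

## 2. Statement of the results

All groups are defined over $F$. We use the same letter for a group and its $F$-points when no confusion can arise. Let $\varpi$ be a uniformizer, $q$ the order of the residue field, and $\psi$ the additive character defining $\omega$. The group $\tilde G$ is the pull-back of the metaplectic cover of $Sp(V)$. It may be split, in which case genuine representations are just representations of $G$.

For an algebraic $H$-module $W$ and a cocharacter $\beta$ of $H$ over $F$, let $W=\bigoplus_kW_k$ be the weight decomposition and put $|W|_\beta=\sum_k|k|\dim W_k$.

**Definition:** The triple $(G,H,V)$ is *strongly tempered* if
$$|\mathfrak g|_\beta+|V|_\beta>2\,|\mathfrak h|_\beta\quad\text{for all }\beta\ne0.\tag{2.1}$$

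For $V=0$ this is the usual notion; compare [BK]. **We assume (2.1) from now on.** The symbol $H_i(H,\cdot)$ denotes smooth homology. Its dual is $\operatorname{Ext}^i_H(\cdot,\mathbb C)$.

**2.1. Theorem.** *Let $\pi$ be a genuine, admissible, tempered unitary representation of $\tilde G$, and put $\Pi=\pi\otimes\omega$.*

a) *$H_i(H,\Pi)=0$ for $i>0$.*

b) *The integral $B(v,w)=\int_H\langle hv,w\rangle\,dh$ converges absolutely and induces a non-degenerate Hermitian form on $\Pi_H$.*

Let $P=MU$ be a parabolic subgroup of $G$ and $\pi_0$ a genuine irreducible tempered representation of $\tilde M$. Let $\nu\in X^*(M)\otimes\mathbb R$ be dominant with respect to $P$; it may lie on walls. We write $I(\pi_0,\nu)$ for the representation obtained from $\pi_0\otimes|\nu|$ by normalized induction and call it a *standard module*. Every genuine irreducible representation is a quotient of a standard module, by the Langlands classification (see [BJ] for covers).

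**2.2. Theorem.** a) *$H_i(H,I(\pi_0,\nu)\otimes\omega)=0$ for $i>0$.*

b) *$m(I(\pi_0,\nu))\le m(I(\pi_0,0))$.*

c) *$m(I(\pi_0\otimes\chi,0))$ does not depend on the unitary unramified character $\chi$ of $M$.*

**2.3. Corollary.** *If $m(\pi)\le N$ for all irreducible tempered $\pi$, then $m(\pi)\le N$ for all standard modules and all irreducible representations $\pi$.*

Next we turn to multiplicity one. The moment map of $X$ is $[g,(\xi,v)]\mapsto g(\xi+\mu(v))$. Here $\mu:V\to\mathfrak h^*$ is the moment map of $V$, and $\mathfrak h^*\subseteq\mathfrak g^*$ by means of an invariant form.

**Definition:** a) $X$ is *strictly multiplicity free* if

- $\dim X=\dim G+\operatorname{rk}G$,
- the generic isotropy group is trivial, and
- the moment map induces an isomorphism $\mathcal O(\mathfrak g^*)^G\to\mathcal O(X)^G$.

b) A *Chevalley involution* of $(G,H,V)$ is a pair $(\theta,\iota)$, defined over $F$, of the following kind. The first member is an involution of $G$ with $\theta(H)=H$ such that $-\theta$ acts trivially on $\mathcal O(\mathfrak g^*)^G$. The second is a linear involution of $V$ which multiplies the symplectic form by $-1$ and satisfies $\iota(gv)=\theta(g)\iota(v)$.

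**2.4. Theorem.** *Assume that $X$ is strictly multiplicity free and that $(G,H,V)$ has a Chevalley involution. Then $m(\pi)\le1$ for all standard modules and all genuine irreducible representations $\pi$.*

For $H=G$ split, a Chevalley involution always exists (Lemma 4.2). This gives:

**2.5. Corollary.** *Let $G$ be split and $V$ a strictly multiplicity free symplectic representation with $|V|_\beta>|\mathfrak g|_\beta$ for all $\beta\neq0$. Then (1.1) holds.*

An entry of the tables in [Kn1] is strictly multiplicity free precisely when two conditions hold. Its last two columns must read $\mathfrak l=0$ and $1+$. Moreover, the output $\Phi_+^t$ of the algorithm in [Kn1, §3] must be a basis of the character lattice. The condition on the isotropy group cannot be dropped. Indeed, if $\mathbb G_m$ acts on $F^2$ with weights $\pm2$, then a generic even character has multiplicity $|F^\times/F^{\times2}|$.

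**Examples:** 1. Let $G=Sp_4\times G_2$ and $V=F^4\otimes F^7$. Table 1 of [Kn1] gives $\mathfrak l=0$ and $1+$. The weights of $V$ are $\pm\varepsilon_i$ and $\pm\varepsilon_i\pm a_j$, where $a_1+a_2+a_3=0$. Running the algorithm with $\varepsilon_1+a_1$ and then $\varepsilon_2+a_2$ yields
$$\Phi^t_+=\{\varepsilon_1+a_1,\ \varepsilon_2+a_2,\ \varepsilon_2,\ \varepsilon_2-a_3\},$$
which is a basis.

To check (2.1), let $b_1\ge b_2\ge0$ be the numbers $|\varepsilon_i(\beta)|$, and let $x+y\ge x\ge y\ge0$ be the numbers $|a_j(\beta)|$. Then
$$|\mathfrak g|_\beta=8b_1+4b_2+12x+8y,$$
$$|V|_\beta=\sum_i\bigl(2b_i+4\max(b_i,x+y)+4\max(b_i,x)+4\max(b_i,y)\bigr).$$
Hence $|V|_\beta-|\mathfrak g|_\beta\ge2b_1+2\max(b_2,y)$. If the right hand side is zero, the difference equals $4x$. Thus (1.1) holds for every irreducible genuine representation of $\tilde G$.

2. Let $G=GL_{n+1}\times GL_n$, $H=GL_n$ and $V=0$. Alternatively, let $G=Sp_{2n}\times Sp_{2n}$, $H=Sp_{2n}$, and let $V$ be the defining representation of the first factor. Theorem 2.4 applies and gives new proofs of the corresponding results in [AGRS] and [Su].

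3. Let $G=H\times H$, and let $V$ be any symplectic representation of the first factor with finite kernel. Then (2.1) holds, so Theorems 2.1 and 2.2 apply. Here $X$ is usually far from multiplicity free.

## 3. The tool box

Let $J=(V\times F)\rtimes G$ be the Jacobi group, where $V\times F$ is the Heisenberg group, and let $Z=F$ be the center of the latter. If $\pi$ is genuine, then $\pi\otimes\omega$ is a representation of $J$ on which $Z$ acts by $\psi$. It is admissible or irreducible if $\pi$ is.

We call a unitary representation of $J$ *tempered* if it has the form $\pi\otimes\omega$ with $\pi$ genuine and weakly contained in $L^2(\tilde G)$. By the Stone–von Neumann theorem, $\mathcal R=\operatorname{Ind}_Z^J\psi$ is tempered and weakly contains every tempered representation.

For a compact open subgroup $K\subseteq J$ let $e_K$ be the projection onto the $K$-fixed vectors. For $g\in G$ put $\Xi(g)=\operatorname{vol}(K\cap gKg^{-1})^{1/2}$. Up to bounded factors, $\Xi$ is independent of $K$ and is invariant under inversion and under translation by compact sets.

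**3.1. Lemma.** *The function $\Xi$ is integrable over $H$. So is $h\mapsto\|e_Khe_K\|$, where the operator norm is taken in any tempered representation of $J$.*

*Proof:* Let $S$ be a maximal split torus of $H$. By the Cartan decomposition, $H$ is covered by the sets $C\beta(\varpi)C$ with $\beta\in X_*(S)$ and $C$ a fixed compact set. Their volumes are $O(q^{|\mathfrak h|_\beta/2})$. For $h=\beta(\varpi)$ we have
$$\Xi(h)=O\bigl(q^{-(|\mathfrak g|_\beta+|V|_\beta)/4}\bigr).$$

The same bound holds for $\|e_Khe_K\|$ up to a factor which is polynomial in $\beta$. To see this, shrink $K$ so that $e_K$ is dominated by a tensor product of projections for $\pi$ and for $\omega$, the latter of finite rank. The factor $\pi$ contributes $q^{-|\mathfrak g|_\beta/4}$ times a polynomial, by [CHH] and Harish-Chandra's estimate [Wa, II.1.1]. The factor $\omega$ contributes $q^{-|V|_\beta/4}$, as one sees in the Schrödinger model of an $S$-stable polarization.

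Both sides of (2.1) are piecewise linear in $\beta$. So the resulting sums over $\beta$ converge geometrically. $\square$

**The building.** Let $\mathcal B$ be the enlarged Bruhat–Tits building of $H$. By [La], every algebraic $H$-module $W$ carries a family of ultrametric norms $|\cdot|_x$, $x\in\mathcal B$, with the following properties.

- $|hw|_{hx}=|w|_x$ for $h\in H$.
- If $x$ lies in the apartment of a maximal split torus $S$, then the weight spaces of $S$ are orthogonal for $|\cdot|_x$. Moreover, $|w|_{x+\beta}=q^{-\langle\chi,\beta\rangle}|w|_x$ for $w$ of weight $\chi$ and $\beta\in X_*(S)\otimes\mathbb R$.

In particular, $x\mapsto\log|w|_x$ is continuous and convex for every $w\ne0$.

Fix a faithful $J$-module $W$ and equip $\operatorname{End}W$ with the operator norms. In each apartment consider the walls together with the hyperplanes $\{x:|a|_x=1\}$, where $a$ runs through the vectors of non-zero weight in $W$ and $\operatorname{End}W$. This is a locally finite arrangement, and its faces are bounded because $W$ is faithful. We call these relatively open faces *cells*. They form an $H$-stable subdivision of $\mathcal B$ with finitely many orbits and compact open stabilizers. We write $\rho\le\tau$ if $\rho\subseteq\overline\tau$.

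Fix an integer $n\ge0$ and put
$$K_x=\{j\in J:\ |j-1|_x<q^{-n}\}.$$
This is a compact open subgroup which depends only on the cell $\tau$ containing $x$. We denote it by $K_\tau$ and put $e_\tau=e_{K_\tau}$. If $\rho\le\tau$, then $K_\rho\subseteq K_\tau$. As $n\to\infty$, each $K_\tau$ shrinks to $\{1\}$.

Given cells $\tau\ni y$ and $\sigma\ni x$, let $\tau\circ\sigma$ be the cell which the segment from $y$ to $x$ enters first. In an apartment containing both cells, $\tau\circ\sigma$ lies on the same side of each hyperplane as $\tau$, unless the hyperplane contains $\tau$. In that case it has the position of $\sigma$. It follows that $\tau\le\tau\circ\sigma$, and that
$$\sigma'\circ\sigma=\sigma,\qquad(\tau\circ\sigma')\circ\sigma=\tau\circ\sigma\qquad\text{for }\sigma'\le\sigma.\tag{3.1}$$

**3.2. Lemma.** *$e_\tau e_\sigma=e_{\tau\circ\sigma}e_\sigma$.*

*Proof:* Choose $z\in\tau\circ\sigma$ on the segment $[y,x]$. Choose a cocharacter of $S$ which has the same sign as $x-y$ on every weight of $\operatorname{End}W$.

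By Gaussian elimination, every $j\in K_z$ factors in $GL(W)$ as $j=u_-\,l\,u_+$. Here $u_--1$, $l-1$ and $u_+-1$ have negative, zero and positive weights respectively, and their $z$-norms are less than $q^{-n}$. The three factors lie in $J$ by [CGP, Prop. 2.1.8].

The norms of vectors of positive weight decrease along $[y,x]$, and those of negative weight increase. Hence $u_-\in K_y$ and $lu_+\in K_z\cap K_x$. Thus $K_z=K_y(K_z\cap K_x)$, which implies the assertion. $\square$

A *flag* of dimension $i$ is a chain of cells $\varphi=(\rho_0<\dots<\rho_i)$, that is, a simplex of the barycentric subdivision. We call $\rho_0$ its *bottom* and $\rho_i$ its *top*, and we put $K_\varphi=K_{\rho_i}$ and $e_\varphi=e_{\rho_i}$.

For a smooth representation $\Pi$ of $J$ let
$$C^n_i(\Pi)=\bigoplus_{\dim\varphi=i}\Pi^{K_\varphi}$$
with the simplicial boundary map. Let $\overline C{}^n(\Pi)$ be the complex of $H$-coinvariants. It is finite dimensional if $\Pi$ is admissible. The union of the complexes $C^n(\Pi)$ is the simplicial chain complex of $\mathcal B$ tensored with $\Pi$. Since $\mathcal B$ is contractible, this is a projective resolution of the $H$-module $\Pi$. Therefore
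$$H_i(H,\Pi)=\varinjlim_nH_i\bigl(\overline C{}^n(\Pi)\bigr).\tag{3.2}$$

We need the following count of flags.

**3.3. Lemma.** *Let $\sigma,\tau$ be cells with $\tau\circ\sigma=\tau$, and let $\Sigma\subseteq\mathcal B$ be an open convex set which meets $\sigma$. Consider the flags $\varphi$ whose bottom meets $\Sigma$ and whose top $\rho$ satisfies $\rho\circ\sigma=\tau$. Then $\sum_\varphi(-1)^{\dim\varphi}=\delta_{\tau\sigma}$.*

*Proof:* For a union $A$ of closed faces of $\tau$, let $\chi(A)$ be the alternating number of flags in $A$ whose bottom meets $\Sigma$. As $\Sigma$ is open, all members of such a flag meet $\Sigma$.

If $A$ is a single closed face, these flags form a cone when $A$ meets $\Sigma$, and there are none otherwise. By inclusion–exclusion, $\chi(A)$ is therefore always the Euler characteristic of $A\cap\Sigma$.

Choose $x\in\sigma\cap\Sigma$ and work in an apartment containing $\sigma$ and $\tau$. Since $\tau\circ\sigma=\tau$, the point $x$ lies in the affine span of $\tau$. Let $A$ be the union of those closed facets of $\tau$ for which $x$ is not strictly on the inner side. A face $\rho$ of $\tau$ satisfies $\rho\circ\sigma=\tau$ exactly when $\rho\not\subseteq A$. So our sum equals $\chi(\overline\tau)-\chi(A)$.

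If $\tau=\sigma$, then $A$ is empty and the sum is $1$. Otherwise, for $z\in\overline\tau$ let $r(z)$ be the point of $[x,z]\cap\overline\tau$ nearest to $x$. The map $r$ is continuous and takes values in $A$. The straight homotopy from the identity to $r$ preserves $A$. It also preserves $\overline\tau\cap\Sigma$, because $\Sigma$ is convex and contains $x$. Hence the inclusion $A\cap\Sigma\subseteq\overline\tau\cap\Sigma$ is a homotopy equivalence, and the sum is $0$. $\square$

**The contraction.** Let $\mathcal H$ be a tempered representation of $J$, realized as the space of $L^2$-sections of an equivariant Hilbert bundle over a $J$-space $Y$. Suppose we are given a measurable family of open convex sets $\Sigma_y\subseteq\mathcal B$, $y\in Y$, with
$$\Sigma_{hy}=h\Sigma_y\quad(h\in H),\qquad\Sigma_{ky}\cap\overline\tau=\Sigma_y\cap\overline\tau\quad(k\in K_\tau).\tag{3.3}$$

Let $p_\rho$ be multiplication by the indicator function of $\{y:\Sigma_y\cap\rho\ne\emptyset\}$. For $\rho\le\tau$ we have $p_\rho\le p_\tau$, and $p_\rho$ commutes with $e_\tau$. For a flag $\varphi$ with bottom $\rho$ put $p_\varphi=p_\rho$ and $\mathcal H_\varphi=p_\varphi e_\varphi\mathcal H$. This space grows when $\varphi$ is replaced by a subflag. So we obtain a complex of smooth $H$-modules
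$$D_i=\bigoplus_{\dim\varphi=i}\mathcal H_\varphi .$$
We write its elements as sums of pairs $(\varphi,v)$. Let $\epsilon:D_0\to\mathcal H$ be the summation map and $\overline D$ the complex of coinvariants.

By Lemma 3.1, the form $B(v,w)=\int_H\langle hv,w\rangle\,dh$ is defined on $\epsilon(D_0)$. Our main tool is:

**3.4. Proposition.** a) *$H_i(\overline D)=0$ for $i>0$.*

b) *The form $(c,c')\mapsto B(\epsilon c,\epsilon c')$ is non-degenerate on $H_0(\overline D)$.*

*Proof:* We construct a homotopy as a sum of local terms, one for each cell.

*Step 1: local complexes.* For a cell $\tau$, let $D(\tau)\subseteq D$ be the sum of the spaces $p_\varphi e_\tau\mathcal H$ over all flags $\varphi$ in $\overline\tau$. Let $\kappa_\tau$ be the cone operator on $D(\tau)$. It appends $\tau$ to a flag of dimension $i$, with sign $(-1)^{i+1}$, and it kills the flags with top $\tau$. We have $z=\partial\kappa_\tau z$ if $z\in D(\tau)$ is a cycle of positive degree, and also if $z$ has degree $0$ and $\epsilon z=0$.

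We say that a linear map from a subspace of $\mathcal H$ to $D(\tau)$ is *of type $\tau$* if it has the form
$$v\mapsto\sum_\varphi(\varphi,a_\varphi\,p_\varphi e_\tau v),$$
where $\varphi$ runs through flags in $\overline\tau$ and the $a_\varphi$ are polynomials in the operators $p_\rho$ with $\rho\le\tau$. Composition with $\kappa_\tau$ preserves the type. By Lemma 3.2, a map of type $\rho$ becomes a map of type $\rho\circ\sigma$ when restricted to $K_\sigma$-fixed vectors. An example of a map of type $\rho$ is
$$E_\rho(v)=\sum_{\varphi\text{ with top }\rho}(-1)^{\dim\varphi}\bigl(\operatorname{bottom}\varphi,\ p_\varphi e_\rho v\bigr)\in D_0 .$$

*Step 2: the recursion.* We define maps $s_\tau:D_i\to D_{i+1}$ by induction on $i$. Let $c=(\varphi,v)$, where $\varphi$ has dimension $i$ and top $\sigma$. Put
$$z_\tau(c)=\delta_{\tau\sigma}\,c-\sum_{\rho\circ\sigma=\tau}E_\rho(v)\quad\text{if }i=0,$$
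$$z_\tau(c)=\delta_{\tau\sigma}\,c-\sum_{\rho\circ\sigma=\tau}s_\rho(\partial c)\quad\text{if }i>0,$$
and $s_\tau(c)=\kappa_\tau z_\tau(c)$. The sums run over faces $\rho$ of $\tau$. By induction and Step 1, both $z_\tau(c)$ and $s_\tau(c)$ are of type $\tau$ as functions of $v$. They vanish unless $\tau\circ\sigma=\tau$.

We claim that
$$\partial s_\tau(c)=z_\tau(c).\tag{3.4}$$

Let $i=0$. Then $\epsilon z_\tau(c)=\delta_{\tau\sigma}v-N_\tau e_\tau v$, where $N_\tau(y)$ is the alternating sum of Lemma 3.3 formed with $\Sigma=\Sigma_y$. The function $N_\tau$ is $K_\tau$-invariant by (3.3), so $N_\tau e_\tau v=e_\tau N_\tau v$. On the support of $v$ the set $\Sigma_y$ meets $\sigma$. Hence $N_\tau v=\delta_{\tau\sigma}v$ by Lemma 3.3. This gives $\epsilon z_\tau(c)=0$, and (3.4) follows.

Let $i>0$, and let $c'=(\varphi',v)$ be one of the terms of $\partial c$. The top of $\varphi'$ is a face of $\sigma$. So (3.1) and the induction hypothesis give
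$$\sum_{\rho\circ\sigma=\tau}\partial s_\rho(c')=\delta_{\tau\sigma}\,c'-\sum_{\rho\circ\sigma=\tau}s_\rho(\partial c').$$
For $i=1$ one has to replace $s_\rho(\partial c')$ by $E_\rho(v)$. Now take the alternating sum over all $c'$. The last terms cancel: for $i>1$ because $\partial^2=0$, and for $i=1$ because they do not depend on $c'$. Hence $\partial z_\tau(c)=0$, which proves (3.4).

*Step 3: summation.* Let $\hat D$ be the completion of $D$ for the norm $\sum_\varphi\|v_\varphi\|$. The number of faces of a cell is bounded, and so is the depth of the recursion. Hence there is a constant $C$ with
$$\|s_\tau(c)\|,\ \|E_\tau(v)\|\le C\,\|e_\tau e_\sigma\|\,\|v\|.$$
There are finitely many orbits of cells, so $\sum_\tau\|e_\tau e_\sigma\|<\infty$ by Lemma 3.1. Thus $s=\sum_\tau s_\tau$ and $E=\sum_\tau E_\tau$ converge in $\hat D$. Both maps are $H$-equivariant, since no choices were made. Summing (3.4) over $\tau$ gives
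$$\partial s+s\partial=\mathrm{id}\quad\text{in positive degrees},\qquad\partial s=\mathrm{id}-E\epsilon\quad\text{in degree }0.\tag{3.5}$$

The complex $\overline D$ is a finite sum of Hilbert spaces $(\mathcal H_\varphi)^{H_\varphi}$, where $H_\varphi$ is the stabilizer of $\varphi$. The projection $D\to\overline D$ is bounded, so it extends to an $H$-invariant chain map $\hat D\to\overline D$. Therefore (3.5) descends to $\overline D$. This proves a).

For b), let $c\in D_0$ and $v=\epsilon c$. The image of $E(v)$ in $\overline D_0$ is the class of
$$\sum_{\varphi\bmod H}\frac{(-1)^{\dim\varphi}}{\operatorname{vol}H_\varphi}\Bigl(\operatorname{bottom}\varphi,\ \int_Hp_\varphi e_\varphi hv\,dh\Bigr).$$
If $B(v,w)=0$ for all $w\in\epsilon(D_0)$, then all these integrals vanish. By (3.5), the class of $c$ is then a boundary. $\square$

## 4. Proofs of the main theorems

*Proof of Theorem 2.1:* We apply Proposition 3.4 to the Hilbert completion of $\Pi$, taking for $Y$ a point and $\Sigma=\mathcal B$. Then $D=C^n(\Pi)$, so a) follows from (3.2).

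Suppose $v\in\Pi$ and $B(v,\cdot)=0$. For large $n$ the vector $v$ is fixed by some $K_\sigma$. Then $(\sigma,v)$ is a boundary in $\overline C{}^n(\Pi)$, and so $v$ maps to zero in $\Pi_H$. This proves b). $\square$

Proposition 3.4 b) also shows that $H_0(\overline C{}^n(\Pi))\to\Pi_H$ is injective. Let $\chi_n(\pi)$ denote the Euler characteristic of $\overline C{}^n(\pi\otimes\omega)$. We conclude that, for tempered $\pi$,
$$\chi_n(\pi)\ \text{increases to}\ m(\pi)\quad\text{as }n\to\infty.\tag{4.1}$$

*Proof of Theorem 2.2:* Let $Q\subseteq J$ be the preimage of $P$, and let $\Pi_0$ be the representation $\pi_0\otimes\omega$ of $Q$. Then $\Pi=I(\pi_0,\nu)\otimes\omega$ consists of the smooth functions $f:J\to\Pi_0$ with
$$f(ja)=\delta_P(a)^{-1/2}\,|\nu(a)|^{-1}\,\Pi_0(a)^{-1}f(j)\qquad(a\in Q).$$

*Step 1: convex sets.* Since $\nu$ is dominant, we can write $\nu=\sum_it_i\chi_i$ with real numbers $t_i\ge0$, where each $\chi_i$ is the character by which $P$ acts on a line $Fw_i$ in some algebraic $G$-module $W_i$. Choose norms on the $W_i$ as in §3, and let $J$ act on $W_i$ through $G$.

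Let $Y$ be the quotient of $J\times\mathbb R$ by the action $(j,t)\cdot a=(ja,\,t+\log|\nu(a)|)$ of $Q$. For $y=[j,t]$ put
$$\Sigma_y=\Bigl\{x\in\mathcal B:\ \sum_it_i\log|jw_i|_x<t\Bigr\}.$$
This set is well defined and open. It is convex because all $t_i\ge0$.

The first condition in (3.3) is clear. The second holds for all large $n$. Indeed, there are finitely many orbits of cells, so for large $n$ each $K_\tau$ preserves the norms $|\cdot|_x$ on the $W_i$ for all $x\in\overline\tau$.

*Step 2: Hardy spaces.* Let $\mathcal H$ be the space of square integrable functions $f$ on $J\times\mathbb R$, with values in the completion of $\Pi_0$, such that
$$f((j,t)\cdot a)=\delta_P(a)^{-1/2}\,\Pi_0(a)^{-1}f(j,t).$$
By Fourier transform in $t$, this is a direct integral of the representations $I(\pi_0\otimes|\nu|^{iu},0)\otimes\omega$ with $u\in\mathbb R$. So $\mathcal H$ is tempered, and Proposition 3.4 applies. Define
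$$Tf(j,t)=f(j,t)-2\int_0^\infty e^{-u}f(j,t-u)\,du,\qquad Lf(j)=\int_{\mathbb R}e^{-t}f(j,t)\,dt .$$
The operator $T$ multiplies the Laplace transform $\int e^{-zt}f\,dt$ by $(z-1)/(z+1)$. Hence $T$ is unitary on $\mathcal H$, and it commutes with $J$. By the Paley–Wiener theorem, the sequence
$$0\to L^2(c,\infty)\xrightarrow{\,T\,}L^2(c,\infty)\xrightarrow{\,L\,}\mathbb C\to0\tag{4.2}$$
is exact for every $c\in\mathbb R$.

Let $\varphi$ be a flag, and let $j_k$ be representatives of the finite set $K_\varphi\backslash J/Q$. Let $U_k$ be the finite dimensional space of vectors in $\Pi_0$ which are fixed by $Q\cap j_k^{-1}K_\varphi j_k$. The characters $|\nu|$ and $\delta_P$ are trivial on this compact group. So evaluation at the $j_k$ gives isomorphisms
$$\mathcal H_\varphi\cong\bigoplus_kL^2(c_k,\infty)\otimes U_k,\qquad\Pi^{K_\varphi}\cong\bigoplus_kU_k,$$
where $c_k$ is the infimum of $\sum_it_i\log|j_kw_i|_x$ over the bottom of $\varphi$. A change of variables shows that $Lf$ satisfies the transformation law of $\Pi$.

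Thus (4.2) yields an exact sequence of complexes of $H$-modules
$$0\to D\xrightarrow{\,T\,}D\xrightarrow{\,L\,}C^n(\Pi)\to0.$$
It remains exact after taking coinvariants, because the stabilizers of flags are compact.

*Step 3: conclusion.* The operator $T$ is unitary and commutes with $H$, so it preserves $B$. By Proposition 3.4 b), it is injective on $H_0(\overline D)$. The long exact sequence and Proposition 3.4 a) now give
$$H_i(\overline C{}^n(\Pi))=0\quad\text{for }i>0\text{ and all large }n.$$
Together with (3.2) this proves a).

Unramified characters are trivial on compact subgroups. By Mackey's formula, the restriction of $\Pi$ to the compact group $H_\varphi K_\varphi$ is therefore independent of $\nu$, and it does not change when $\pi_0$ is twisted by an unramified character. The same is then true of $\chi_n(I(\pi_0,\nu))$. With (4.1) this proves c). It also gives, for large $n$,
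$$\dim H_0(\overline C{}^n(\Pi))=\chi_n(I(\pi_0,\nu))=\chi_n(I(\pi_0,0))\le m(I(\pi_0,0)).$$
Passing to the limit (3.2) proves b). $\square$

*Proof of Corollary 2.3:* Every irreducible tempered representation is a direct summand of a representation induced from one which is square integrable modulo the center. So each standard module is a direct summand of some $I(\pi_0,\nu)$ with $\pi_0$ square integrable modulo the center. For such $\pi_0$, the representation $I(\pi_0\otimes\chi,0)$ is irreducible for generic unitary unramified $\chi$. For both facts see [Wa], and [Li] for covers.

Now Theorem 2.2 b) and c) give $m(I(\pi_0,\nu))\le N$. Multiplicities do not increase on passing to quotients, so the corollary follows. $\square$

It remains to treat tempered representations in the multiplicity free case. A Chevalley involution defines an involutive automorphism of $J$, namely $(v,z)g\mapsto(\iota v,-z)\theta(g)$. Composing it with inversion, we get an involutive anti-automorphism
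$$j\mapsto j^*,\qquad\bigl((v,z)g\bigr)^*=\bigl(-\theta(g)^{-1}\iota v,\ z\bigr)\,\theta(g)^{-1}.$$
It preserves $H$ and the Haar measure.

**4.1. Lemma.** *Under the assumptions of Theorem 2.4, we have $j^*\in H(F)\,j\,H(F)$ for all $j$ in a dense Zariski open subset of $J$.*

*Proof:* Neither $*$ nor the action of $H\times H$ changes the coordinate $z$. So we may work on $\overline J=J/Z=V\times G$. The orbit $H\subseteq\overline J$ is closed. Its slice representation is the $H$-module $\mathfrak h^\perp\oplus V$, whose ring of invariants is $\mathcal O(X)^G$. We identify $\mathfrak g$ with $\mathfrak g^*$ by a $\theta$-invariant form.

The map $*$ acts on the slice by $(\xi,v)\mapsto(-\theta\xi,-\iota v)$. This transforms $\xi+\mu(v)$ into $-\theta(\xi+\mu(v))$. Since $\mathcal O(X)^G=\mathcal O(\mathfrak g^*)^G$, it follows that $*$ fixes all invariants of the slice.

Let $f\in\mathcal O(\overline J)^{H\times H}$. Its composition with the formal exponential map of $\overline J$ is an $H$-invariant power series on $\mathfrak h^\perp\oplus V$. Hence $f(j)-f(j^*)$ vanishes on a formal transversal to the orbit $H$. Being invariant, it vanishes everywhere.

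By Luna's slice theorem [Lu], the generic isotropy group of $H\times H$ in $\overline J$ is trivial, and the quotient $\overline J/\!\!/(H\times H)$ has dimension $\operatorname{rk}G$. A generic fiber of the quotient map is irreducible, because $H$ is connected. Its dimension is
$$\dim G+\dim V-\operatorname{rk}G=2\dim H,$$
by the formula for $\dim X$. So this fiber contains exactly one free orbit.

For generic $j$, both $j$ and $j^*$ lie in that orbit. The element of $H\times H$ carrying one to the other is unique, hence rational over $F$. $\square$

*Proof of Theorem 2.4:* By Corollary 2.3 we may assume that $\pi$ is irreducible and tempered. Put $\Pi=\pi\otimes\omega$. For $f\in C_c^\infty(J)$ put $f^*(j)=f(j^*)$, and for a compact open subgroup $K\subseteq J$ consider
$$A(f)=\int_{H\times H}e_K\,h\,f\,h'\,e_K\ dh\,dh'.$$
The function $f$ is bi-invariant under some compact open subgroup. So by Lemma 3.1 this integral converges absolutely in the operator norm of every tempered representation. We claim that
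$$A(f)=A(f^*)\quad\text{on }\Pi.\tag{4.3}$$

Since $\Pi$ is weakly contained in $\mathcal R$, it suffices to prove (4.3) on $\mathcal R$. The matrix coefficients of $A(f)$ between smooth vectors of $\mathcal R$ with compact support modulo $Z$ have the form
$$\int_{H\times H}\int_Jf(j)\,\Phi(hjh')\,dj\,dh\,dh',\tag{4.4}$$
where $\Phi$ is bounded and supported in $C'Z$ for some compact set $C'$.

We show that (4.4) converges absolutely. Let $C$ be the support of $f$ and consider the set of $j\in C$ with $hjh'\in C'Z$. If it contains a point $j_0$, then it lies in $(C''\cap h^{-1}C''h)\,j_0$ for a fixed compact set $C''$. So its volume is $O(\Xi(h)^2)$. In this case $h'$ also differs from $h^{-1}$ by bounded factors in $G$, so that $\Xi(h')$ and $\Xi(h)$ are comparable. The volume is therefore $O(\Xi(h)\Xi(h'))$, which is integrable over $H\times H$ by Lemma 3.1.

Consequently (4.4) equals $\int_Jf(j)O(j)\,dj$, where $O(j)=\int_{H\times H}\Phi(hjh')\,dh\,dh'$ is locally integrable and bi-invariant under $H$. By Lemma 4.1 we have $O(j^*)=O(j)$ almost everywhere. This proves (4.3).

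Now we follow Gelfand and Kazhdan. For $v\in\Pi$ let $\overline v=\int_Hhv\,dh$. This is a generalized vector, and $f\overline v\in\Pi$ for all $f\in C_c^\infty(J)$. By Theorem 2.1 b), the map $v\mapsto\overline v$ is injective on $\Pi_H$.

Let $v,w\in\Pi$ have non-zero classes in $\Pi_H$, and put $\Theta(f)=B(f\overline v,w)$. Then $\Theta(f)=\Theta(f^*)$ by (4.3). Since $\Pi$ is irreducible, the following conditions on $f$ are equivalent:

- $f\overline v=0$;
- $\Theta(f'*f)=0$ for all $f'$;
- $\Theta(f^**f')=0$ for all $f'$;
- $B(f^*u,w)=0$ for all $u\in\Pi$.

The last condition does not involve $v$. So all non-zero vectors $\overline v$ have the same annihilator. For two of them, the rule $f\overline v_1\mapsto f\overline v_2$ defines an endomorphism of the $J$-module $\Pi$, which is a scalar by Schur's lemma. Hence $\overline v_1$ and $\overline v_2$ are proportional, and $m(\pi)\le1$. $\square$

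Corollary 2.5 follows from Theorem 2.4 and our last lemma. The involution $\theta$ in its proof is the one studied by Prasad [Pr2].

**4.2. Lemma.** *If $G$ is split, then $(G,G,V)$ has a Chevalley involution.*

*Proof:* Fix a pinning. Let $\theta$ be the pinned automorphism acting as $-w_0$ on the maximal torus, composed with conjugation by $\rho^\vee(-1)$. Then $\theta$ is an involution, and $-\theta$ acts trivially on $\mathcal O(\mathfrak g^*)^G$. Moreover $\theta(\eta)=-\eta$, where $\eta$ is the sum of the negative simple root vectors.

Let $U$ be an irreducible module with highest weight $\lambda$ and highest weight vector $u$, and put $N=\langle\lambda,2\rho^\vee\rangle$. Then $\eta^Nu$ is a lowest weight vector, and the twist of $U$ by $\theta$ is isomorphic to $U^*$. As in [Kn1, §2], $V$ is an orthogonal sum of modules $U\oplus U^*$ and of irreducible symplectic modules $U$. We treat these two cases separately.

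Up to a scalar, there is a unique non-zero bilinear form on $U$ with $(gu_1,\theta(g)u_2)=(u_1,u_2)$. The operator $\eta$ is self-adjoint for it. Hence $(u,\eta^Nu)=(\eta^Nu,u)\ne0$, and the form is symmetric. The resulting isomorphism $U\to U^*$ and its inverse define the required $\iota$ on $U\oplus U^*$.

If $U$ is symplectic, then $N$ is odd, because $\eta$ is skew-adjoint for the symplectic form. Let $\iota$ be the $\theta$-twisted automorphism of $U$ with $\iota u=u$. Then $\iota^2=1$ and $\iota(\eta^Nu)=-\eta^Nu$. So $\iota$ multiplies the symplectic form by $-1$. $\square$
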